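\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\avg}{avg}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Sharp Strichartz estimates for non-even exponents]{Sharp Strichartz estimates for intervals of exponents in dimensions one and two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gaussians are known to be the extremizers of the $L^q_tL^p_x$-Strichartz estimate for the Schr\"odinger equation in three cases, in each of which $p$ is an even integer dividing $q$.
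We prove that they are the only extremizers for all admissible pairs with $3\le p\le 4$ on $\R$ and with $7/2\le p\le 4$ on $\R^2$.
This confirms a conjecture of Gon\c{c}alves (2019) in these ranges and gives, in particular, the optimal constant in the $L^{12}_tL^3_x$ estimate.
The proof combines an explicit stability estimate at $p=4$, obtained from means of orthogonal projections, with the Euler--Lagrange equation.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Solutions of the free Schr\"odinger equation on $\R^d$ obey the Strichartz estimate
\begin{equation}\label{eq:Str}
\norm{e^{it\Delta}f}_{L^q_tL^p_x}\le C\norm{f}_{L^2(\R^d)}
\end{equation}
whenever
\begin{equation}\label{eq:adm}
p,q\in[2,\infty],\qquad \frac dp+\frac2q=\frac d2,\qquad (p,q,d)\ne(\infty,2,2);
\end{equation}
see Strichartz \cite{Str}, Keel and Tao \cite{KT}, and the references there.
Shao \cite[Corollary 1.8]{Shao} proved that the optimal constant is attained when $2<p,q<\infty$.
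The natural candidates for the extremizers are the \emph{Gaussians}
\[
G\coloneqq\{\,C\exp(A\abs{x}^2+B\cdot x): A,C\in\C,\ B\in\C^d,\ \Re A<0,\ C\ne0\,\}.
\]
They are indeed the only extremizers for $(p,q,d)=(6,6,1)$ and $(4,4,2)$, by Foschi \cite{Fos} and Hundertmark and Zharnitsky \cite{HZ}, and for $(4,8,1)$, by Carneiro \cite{Car} and Bennett, Bez, Carbery, and Hundertmark \cite{BBCH}.
In these cases the $q$-th power of the left-hand side of \eqref{eq:Str} is a polynomial in $f$ and $\bar f$, and the proofs depend on this fact.
Extending \cite[Conjecture 1.7]{HZ}, Gon\c{c}alves proposed the following.

\begin{conjecture}[{\cite[Conjecture 1]{Gon}}]\label{conj}
Gaussians are the extremizers of \eqref{eq:Str} for the exponents \eqref{eq:adm} with $p>2$.
\end{conjecture}

Gon\c{c}alves and Negro \cite{GN} proved that Gaussians are local extremizers when $p=q$.
Gon\c{c}alves, Negro, and Oliveira e Silva \cite[Theorem 1.2]{GNO} showed, among other things, that they are local extremizers for $2<p<10$ when $d=1$ and for $2<p<6$ when $d=2$, and that Conjecture \ref{conj} fails above these thresholds.
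They left open the global problem below the thresholds.
We solve it on two intervals.

\begin{theorem}\label{thm:main}
Let $(p,q,d)$ satisfy \eqref{eq:adm}, and assume that
\[
d=1,\quad 3\le p\le4,\qquad\text{or}\qquad d=2,\quad 7/2\le p\le4 .
\]
Then every $f\in L^2(\R^d)\setminus\{0\}$ satisfies
\begin{equation}\label{eq:main}
\norm{e^{it\Delta}f}_{L^q_tL^p_x}^q\le\frac12\Bigl(\frac2p\Bigr)^{2/(p-2)}\norm{f}_{L^2(\R^d)}^q,
\end{equation}
with equality if and only if $f\in G$.
\end{theorem}

The case $p=3$ reads as follows.

\begin{corollary}
For $f\in L^2(\R)\setminus\{0\}$, we have
\[
\int_\R\Bigl(\int_\R\abs{e^{it\Delta}f(x)}^3\,dx\Bigr)^4dt\le\frac29\norm{f}_{L^2(\R)}^{12},
\]
with equality if and only if $f\in G$.
\end{corollary}

The endpoints of the intervals come from our method, and we make no claim about Conjecture \ref{conj} outside them.

By H\"older's inequality, an extremizer for $p<4$ is a near-extremizer for $p=4$.
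We therefore need a stability estimate at $p=4$ which applies to all complex data and has a good constant.
For $\norm{f}_{L^2}=1$, we write
\[
E(f)\coloneqq1-4\norm{e^{it\Delta}f}_{L^{8/d}_tL^4_x}^{8/d},\qquad
\delta(f)\coloneqq\inf_{g\in G}\norm{f-g}_{L^2}.
\]

\begin{theorem}\label{thm:stab}
Let $\norm{f}_{L^2(\R^d)}=1$, $E=E(f)$, and $\delta=\delta(f)$.
If $d=1$ and $E\le1/9$, then
\begin{equation}\label{eq:stab1}
\delta^2\le\frac{56E}{24+21E}.
\end{equation}
If $d=2$, then
\begin{equation}\label{eq:stab2}
\delta^2\le11E\qquad\text{and}\qquad\delta^2(1-\delta^2)^2\le2E .
\end{equation}
\end{theorem}

For non-negative data, effective stability estimates were proved in \cite[Theorem 1.4]{GNO}, with constants that are too weak for our purpose.

The proof of Theorem \ref{thm:stab} uses several known ideas.
Averaging the Hundertmark--Zharnitsky projection over a finite group and estimating the mean on spherical harmonics is the method used for even data by Gon\c{c}alves and Zagier \cite{GZ} and Suzuki \cite{Suz}; we use permutations in place of sign changes.
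Our induction on the number of tensor factors is modelled on the work of Carlen, Carvalho, and Loss \cite{CCL} and Carlen, Geronimo, and Loss \cite{CGL} on Kac's master equation.
Closely related estimates, which bound the distance to Gaussians by the failure of rotation invariance of a tensor power, were recently obtained in quantum property testing \cite{BCWW,IOPTZ,YPH}.
The second inequality in \eqref{eq:stab2} adapts the witness argument of West and Larocca \cite[Lemma 1]{WL}.

\subsection*{Organization of the paper}
Section \ref{sec:prelim} contains the lens transform, some Hermite integrals, and a pointwise inequality.
Theorem \ref{thm:stab} is proved in Section \ref{sec:stab}.
In Section \ref{sec:EL}, we derive an inequality that every extremizer satisfies.
In Section \ref{sec:proof}, we show that a non-Gaussian extremizer would violate it.

\section{Preliminaries}\label{sec:prelim}

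Throughout, $d\in\{1,2\}$, $3\le p\le4$, and
\[
k\coloneqq\frac p2,\quad \varepsilon\coloneqq k-1,\quad b\coloneqq2k-3,\quad
\beta\coloneqq\frac qp=\frac{2}{d\varepsilon},\quad s\coloneqq\frac1k,\quad v\coloneqq1-s .
\]
The symbol $\avg$ denotes the mean over $\theta\in[0,2\pi)$.

\subsection{The lens transform and the nearest Gaussian}
Let $\phi(x)\coloneqq\pi^{-d/4}e^{-\abs x^2/2}$ and $\mathcal N\coloneqq(-\Delta+\abs x^2-d)/2$.
The lens transform (see \cite[Section 2.1]{GNO}, where time is rescaled by a factor $2$) gives
\[
\norm{e^{it\Delta}f}_{L^q_tL^p_x}^q=\frac\pi2\avg\norm{e^{-i\theta\mathcal N}f}_{L^p}^q .
\]
We put $f_\theta\coloneqq\phi^{-1}e^{-i\theta\mathcal N}f$ and introduce the probability measure $d\nu\coloneqq(k/\pi)^{d/2}e^{-k\abs x^2}dx$.
Since $\norm\phi_{L^p}^q=\pi^{-1}k^{-1/\varepsilon}$, we obtain
\begin{equation}\label{eq:Phi}
\Phi(f)\coloneqq2k^{1/\varepsilon}\norm{e^{it\Delta}f}_{L^q_tL^p_x}^q=\avg\Bigl(\int\abs{f_\theta}^{2k}\,d\nu\Bigr)^\beta .
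\end{equation}
Thus $\Phi(\phi)=1$, and \eqref{eq:main} says that $\Phi\le1$ on the unit sphere of $L^2$.

The quantities $\Phi$, $E$, and $\delta$ are invariant under phases, translations, modulations, unitary dilations, and $e^{it_0\Delta}$.
These symmetries act transitively on the normalized Gaussians, which are, up to a phase,
\[
g_{z,y,\xi}(x)=(\Re z/\pi)^{d/4}e^{-z\abs{x-y}^2/2+i\xi\cdot x},\qquad \Re z>0,\quad y,\xi\in\R^d .
\]
These functions span a dense subspace of $L^2$, and they tend weakly to $0$ when $(z,y,\xi)$ leaves every compact subset of the parameter space.
Hence, for $\norm f_{L^2}=1$, the supremum $a\coloneqq\sup\abs{\ip f{g_{z,y,\xi}}}$ is positive and attained, and $a^2+\delta^2=1$.
If $\delta>0$, then after applying a symmetry we have
\begin{equation}\label{eq:normal}
f=a\phi+\delta h,\qquad \norm h_{L^2}=1,\qquad h\perp\phi,\ x_1\phi,\dots,x_d\phi,\ \abs x^2\phi .
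\end{equation}
The orthogonality relations are the first-order conditions for the supremum.

\begin{proposition}\label{prop:Holder}
If $\norm f_{L^2}=1$ and $\Phi(f)\ge1$, then $E(f)\le\frac29(2-k)$.
If in addition $k\ge7/4$, then $E(f)<0.052$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:Holder}]
If $\norm u_{L^2}=1$, then $\norm u_{L^p}^q\le\norm u_{L^4}^{8/d}$ by H\"older's inequality.
Therefore $E(f)\le1-2k^{-1/\varepsilon}=1-2e^{-\gamma(\varepsilon)}$, where $\gamma(\varepsilon)=\int_0^1(1+t\varepsilon)^{-1}dt$.
The Cauchy--Schwarz inequality gives $(\gamma')^2\le\gamma''$, so this upper bound is convex in $k$.
Its values at $k=3/2$, $7/4$, and $2$ are $1/9$, $0.0516\ldots$, and $0$.
\end{proof}

\subsection{Hermite functions}
The following integrals also appear in the second variation at a Gaussian; see \cite{GN,GNO}.

For $d=1$, define $H_n$ by $\sum_nH_n(x)z^n/\sqrt{n!}=e^{\sqrt2xz-z^2/2}$.
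The functions $H_n\phi$ form an orthonormal basis of $L^2(\R)$, and $\mathcal N(H_n\phi)=nH_n\phi$.
The product of the generating functions at $z$ and $z'$ has $\nu$-integral $e^{szz'-v(z^2+z'^2)/2}$.
Comparing coefficients, we get
\begin{equation}\label{eq:H1}
\mu_n\coloneqq\int H_n^2\,d\nu=\avg(s+v\cos\theta)^n,\qquad
\Bigl(\int H_{2j}\,d\nu\Bigr)^2=4^{-j}\binom{2j}jv^{2j}.
\end{equation}
Since $s\ge v$, the sequence $\mu_n$ is non-increasing.

For $d=2$, put $\zeta=x_1+ix_2$ and define $H_{m,n}$ by
\[
\sum_{m,n}H_{m,n}(x)\frac{z^mw^n}{\sqrt{m!\,n!}}=e^{\zeta z+\bar\zeta w-zw}.
\]
The functions $H_{m,n}\phi$ form an orthonormal basis of $L^2(\R^2)$.
They have $\mathcal N$-eigenvalue $m+n$ and angular momentum $m-n$, so those $H_{m,n}$ with the same value of $m+n$ are also orthogonal in $L^2(\nu)$.
The same computation now produces $e^{s(zz'+ww')-v(zw+z'w')}$, whence
\begin{equation}\label{eq:H2}
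\begin{gathered}
\mu_{m,n}\coloneqq\int\abs{H_{m,n}}^2d\nu=\avg(s+ve^{i\theta})^m(s+ve^{-i\theta})^n,\\
\int H_{j,j}\,d\nu=(-v)^j,\qquad \int H_{m,n}\,d\nu=0\quad(m\ne n).
\end{gathered}
\end{equation}
In particular,
\begin{equation}\label{eq:H2mono}
\mu_{m,n}\le\mu_{j,j}=\avg(1-4sv\sin^2\theta)^j\qquad\text{if } m+n\ge2j .
\end{equation}

\subsection{A pointwise inequality}
The combination on the left-hand side below has no cubic terms in its Taylor expansion at $g=1$.

\begin{proposition}\label{prop:pointwise}
Let $3/2\le k\le2$, $z\in\C$, and $g=1+z$. Then
\[
2k\abs g^{2\varepsilon}\Re g-b\abs g^{2k}\le3+4k\Re z+k\bigl((2k-1)(\Re z)^2+(\Im z)^2\bigr).
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:pointwise}]
By continuity, we may assume $1/2<\varepsilon<1$ and $t\coloneqq\abs g^2>0$.
The right-hand side minus the left-hand side equals
\[
kt+bt^k+b\varepsilon+2k\varepsilon(\Re g)^2-2k(t^\varepsilon+b)\Re g .
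\]
Completing the square in $\Re g$, we bound this from below by
\[
\frac{b(1-\varepsilon)}{2\varepsilon}-\frac{kb}{\varepsilon}t^\varepsilon+kt-\frac{k}{2\varepsilon}t^{2\varepsilon}+bt^{1+\varepsilon}.
\]
The last expression is $kb\varepsilon(1-\varepsilon)$ times the fourth divided difference of $\alpha\mapsto t^\alpha$ at the nodes $0,\varepsilon,1,2\varepsilon,1+\varepsilon$.
It is non-negative because $\partial_\alpha^4t^\alpha=(\log t)^4t^\alpha\ge0$.
\end{proof}

\section{Proof of Theorem \ref{thm:stab}}\label{sec:stab}

Let $O_N$ be the group of orthogonal transformations of $(\R^d)^N$ which fix the diagonal $\{(x,\dots,x)\}$ pointwise.
It contains the permutations of the $N$ factors.
Let $\Pi_N$ be the orthogonal projection of $L^2((\R^d)^N)$ onto the $O_N$-invariant functions.
For $\norm f_{L^2}=1$, we set
\[
Q_N\coloneqq\norm{\Pi_Nf^{\otimes N}}^2,\qquad r_N\coloneqq Q_{N+1}/Q_N .
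\]
We have $Q_N\ge a^{2N}>0$, since tensor powers of Gaussians are $O_N$-invariant.
Also $Q_1=1$, and $r_N\le1$ because $O_N\subset O_{N+1}$.

The link with the Strichartz estimate is the following identity of Hundertmark and Zharnitsky \cite[Theorem 1.3]{HZ}.
If $\mathcal R$ denotes the average over the rotations of $\R^4$ fixing the plane $\{(x_1,x_2,x_1,x_2)\}$, then
\begin{equation}\label{eq:HZ}
4\norm{e^{it\Delta}F}_{L^4(\R\times\R^2)}^4=\norm{\mathcal R(F\otimes F)}^2,\qquad F\in L^2(\R^2).
\end{equation}
We also use Bernstein's inequality for the Legendre polynomials \cite[Theorem 7.3.3]{Sze}:
\begin{equation}\label{eq:Bern}
\abs{P_\ell(\cos\theta)}\le\Bigl(\frac{2}{\pi\ell\sin\theta}\Bigr)^{1/2},\qquad \ell\ge1,\quad 0<\theta<\pi .
\end{equation}

\subsection{Adding one tensor factor}
Let $N_0\coloneqq4$ if $d=1$ and $N_0\coloneqq2$ if $d=2$.
For $N\ge N_0$, we define
\[
\kappa_N\coloneqq
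\begin{cases}
(3N+2)/N^3, & d=1,\\
2/3, & d=2,\ N=2,\\
(2N^2+4N+1-2/N)/N^4, & d=2,\ N\ge3.
\end{cases}
\]

\begin{proposition}\label{prop:gap}
Let $N\ge N_0$. On $L^2((\R^d)^{N+1})$, let $\Pi\coloneqq\Pi_N\otimes1$, and let $S$ exchange the last two factors. Then
\[
\Pi S\Pi\le\kappa_N\Pi+(1-\kappa_N)\Pi_{N+1}.
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:gap}]
We identify the orthogonal complement of the diagonal with $\R^N$ if $d=1$ and with $\C^N$ if $d=2$.
All three operators act only on the angular variable $\omega$ in the unit sphere of this space.
Let $e_j$ be the normalized projection of the $j$-th coordinate vector.
Then $\ip{e_N}{e_{N+1}}=t\coloneqq-1/N$, and $S$ exchanges $e_N$ and $e_{N+1}$.
The range of $\Pi$ consists of the functions of $\ip\omega{e_{N+1}}$, and that of $\Pi_{N+1}$ consists of the constants.

The range of $\Pi$ has an orthogonal basis of zonal spherical functions $R(\ip\omega{e_{N+1}})$ of $O(N)$, respectively $U(N)$, normalized by $R(1)=1$.
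By the product formula for spherical functions, each of them is an eigenfunction of $\Pi S\Pi$ with eigenvalue $R(t)$.
It remains to show that $R(t)\le\kappa_N$ for every non-constant $R$.

\emph{The case $d=1$.}
Here $R_n(t)=\E(t+i\sqrt{1-t^2}\,\eta)^n$, where $\eta$ is a coordinate of a uniform point on $\mathbb S^{N-2}$.
We have $\E\eta^2=1/(N-1)$ and $\E\eta^4=3/(N^2-1)$.
Hence $R_1(t)=R_2(t)=-1/N$ and $R_3(t)=\kappa_N$, while for $n\ge4$,
\[
\abs{R_n(t)}\le\E(t^2+(1-t^2)\eta^2)^2=\frac{1+2(N+1)+3(N^2-1)}{N^4}=\kappa_N .
\]

\emph{The case $d=2$, $N\ge3$.}
The spherical functions are the disc polynomials (see \cite{Fol}), which at real points are
\[
R^{(N)}_{m,n}(t)=\sum_i(-1)^i\binom mi\binom ni\frac{i!}{(N-1)_i}\,t^{m+n-2i}(1-t^2)^i .
\]
Here $(N-1)_i$ is the rising factorial.
For $1\le m+n\le3$, the values are $(-1/N)^{m+n}$, $-1/N$, and $(2N+1)/N^3$, and none exceeds $\kappa_N$.
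Let $\eta$ have the $\mathrm{Beta}(1,N-2)$ law, so that $\E\eta^i=i!/(N-1)_i$, and put $\rho=(t^2+(1-t^2)\eta)^{1/2}$.
Then $R^{(N)}_{m,n}(t)=\E[\rho^{m+n}R^{(2)}_{m,n}(t/\rho)]$.
Spherical functions are bounded by $1$, so $\abs{R^{(N)}_{m,n}(t)}\le\E\rho^4=\kappa_N$ for $m+n\ge4$.

\emph{The case $d=N=2$.}
Put $j=(m+n)/2$, $M=(m-n)/2$, and $J=j(j+1)$.
If $j=1/2$, then $R(t)=-1/2$, so let $j\ge1$.
The number $R^{(2)}_{m,n}(\cos\theta)$ is the diagonal matrix coefficient, at weight $M$, of a rotation through $2\theta$ in the spin $j$ representation of $SU(2)$.
Its square is therefore a matrix coefficient of the conjugation action on operators, taken at the projection onto the weight vector.

That action splits into the spins $\ell=0,\dots,2j$.
The unit vector of weight zero in spin $\ell$ is the diagonal matrix $(q_\ell(M))_M$, where $q_\ell$ are the orthonormal polynomials for the counting measure on $\{-j,\dots,j\}$.
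Consequently,
\[
R(t)^2=\sum_\ell q_\ell(M)^2P_\ell(-1/2),\qquad \sum_\ell q_\ell(M)^2=1 .
\]
With $y=M^2/J$, the numbers $(2j+1)q_\ell(M)^2$ for $\ell=0,1,2$ are
\[
1,\qquad 3y,\qquad \frac{5(3M^2-J)^2}{J(4J-3)}\ge\frac54(1-3y)^2 .
\]
Moreover, $P_\ell(-1/2)=1,-1/2,-1/8,7/16$ for $\ell=0,1,2,3$, and $P_\ell(-1/2)<7/16$ for $\ell\ge4$ by \eqref{eq:Bern}.
Thus
\[
16(2j+1)\Bigl(R(t)^2-\frac7{16}\Bigr)\le9-45y-\frac{45}4(1-3y)^2=-1-\frac54(9y-1)^2<0,
\]
and $\abs{R(t)}<\sqrt7/4<2/3$.
\end{proof}

\begin{proposition}\label{prop:recursion}
We have $\delta^2\le\frac83(1-r_3)$ if $d=1$, and $\delta^2\le11(1-r_1)$ if $d=2$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:recursion}]
Let $N\ge N_0$, $\Psi\coloneqq\Pi_Nf^{\otimes N}$, and $\chi\coloneqq\int\Psi(\cdot,x)\overline{f(x)}\,dx$.
Then $\Pi_{N-1}\chi=\chi$ and $\ip\chi{f^{\otimes(N-1)}}=Q_N$.
By the Cauchy--Schwarz inequality and Proposition \ref{prop:gap},
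\[
\frac{Q_N^2}{Q_{N-1}}\le\norm\chi^2=\ip{S(\Psi\otimes f)}{\Psi\otimes f}\le\kappa_NQ_N+(1-\kappa_N)Q_{N+1}.
\]
This says that $(1-\kappa_N)(1-r_N)\le1-r_{N-1}$. Therefore
\begin{equation}\label{eq:rN}
1-r_N\le\frac{1-r_{N_0-1}}{K}\quad(N\ge N_0),\qquad K\coloneqq\prod_{N\ge N_0}(1-\kappa_N).
\end{equation}

We next relate $Q_N$ to $a$. Let $D=d(N-1)>2$.
The function $g_{z,y,\xi}^{\otimes N}$ is the product of $g_{z,\sqrt Ny,\sqrt N\xi}$ on the diagonal and $\gamma_z(x)=(\Re z/\pi)^{D/4}e^{-z\abs x^2/2}$ on its orthogonal complement $\R^D$.
For radial $\psi\in L^2(\R^D)$, Plancherel's theorem in $\Im z$, followed by a Gamma integral in $\Re z$, gives
\[
\int_{\Re z>0}\abs{\ip\psi{\gamma_z}}^2\frac{d^2z}{(\Re z)^2}=\frac{8\pi}{D-2}\norm\psi^2 .
\]
Together with Plancherel's theorem in $\xi$, this yields
\[
\iiint\abs{\ip f{g_{z,y,\xi}}}^{2N}\frac{dy\,d\xi\,d^2z}{(\Re z)^2}=\Bigl(\frac{2\pi}N\Bigr)^d\frac{8\pi}{D-2}\,Q_N .
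\]
Comparing with the case $N=4$, we find $Q_N\le CN^{d+1}a^{2N-8}$ for $N\ge4$.
Hence $\inf_{N\ge N_0}r_N\le a^2$, and \eqref{eq:rN} gives $\delta^2\le(1-r_{N_0-1})/K$.

If $d=1$, then $K=\prod_{N\ge4}(N+1)^2(N-2)/N^3=3/8$.
If $d=2$, then $\prod_{N=3}^{10}(1-\kappa_N)>0.358$ and, by convexity,
\[
\sum_{N\ge11}\kappa_N\le\int_{10.5}^\infty(2t^{-2}+4t^{-3}+t^{-4})\,dt<0.21 .
\]
Thus $K>\frac13\cdot0.358\cdot0.79>\frac1{11}$.
\end{proof}

\subsection{The one-dimensional case}
\begin{proof}[Proof of \eqref{eq:stab1}]
The orthogonal complement of the diagonal in $\R^4$ is three-dimensional.
We decompose $f^{\otimes4}=\sum_\ell F_\ell$ according to the degree of the spherical harmonics on this space, and put $w_\ell=\norm{F_\ell}^2$.
Each $F_\ell$ is invariant under permutations of the four variables.
Also $w_0=Q_4$ and $\sum_\ell w_\ell=1$.
For a unit vector $e$, let $Z_e$ be the $L^2$-normalized zonal harmonic of degree $\ell$ with pole $e$, so that $\ip{Z_e}{Z_{e'}}=P_\ell(e\cdot e')$.

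By \eqref{eq:HZ} with $F=f\otimes f$, we have $1-E=\norm{\mathcal Rf^{\otimes4}}^2$.
In degree $\ell$, the operator $\mathcal R$ is the projection onto $Z_e$ with $e=\frac12(1,-1,1,-1)$.
The orbit of $e$ under permutations consists of three orthonormal vectors and their negatives.
When pairing with $F_\ell$, we may replace $Z_e$ by its mean over this orbit.
Computing the norm of the mean, we obtain
\[
\norm{\mathcal RF_\ell}^2\le t_\ell w_\ell,\qquad
t_\ell\coloneqq\begin{cases}0,&\ell\text{ odd},\\ (1+2P_\ell(0))/3,&\ell\text{ even}.\end{cases}
\]
Similarly, $\Pi_3\otimes1$ is the projection onto $Z_{e_4}$, and the orbit $e_1,\dots,e_4$ is a regular tetrahedron. Hence
\[
\norm{(\Pi_3\otimes1)F_\ell}^2\le t'_\ell w_\ell,\qquad t'_\ell\coloneqq(1+3P_\ell(-1/3))/4 .
\]

We claim that
\begin{equation}\label{eq:claim}
t'_\ell+\frac7{72}\le\frac78(1-t_\ell)\qquad(\ell\ge1).
\end{equation}
For odd $\ell$, this follows from $P_\ell(-1/3)<1/2$, which is clear for $\ell=1$ and holds for $\ell\ge3$ by \eqref{eq:Bern}.
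For even $\ell$, the claim is equivalent to
\[
54P_\ell(1/3)+42P_\ell(0)\le17,
\]
which we check as follows.
\begin{itemize}
\item For $\ell\ge22$, the left-hand side is at most $78/\sqrt\ell<17$ by \eqref{eq:Bern}.
\item For $\ell=2,6,10,14,18$, we have $P_\ell(0)<0$ and $P_\ell(1/3)<0.3$. Indeed, $P_2(1/3)=-1/3$, $P_6(1/3)=47/243$, and \eqref{eq:Bern} covers the other three.
\item For $\ell=4,8,12$, we have $P_\ell(0)\le3/8$, and the three-term recurrence gives $P_\ell(1/3)=1/81$, $-0.272\ldots$, $-0.103\ldots$, respectively.
\item For $\ell=16,20$, we have $P_\ell(0)<0.197$, and $P_\ell(1/3)=0.158\ldots$, $0.140\ldots$, respectively.
\end{itemize}

Now let $\gamma\coloneqq7E/8\le7/72$. By \eqref{eq:claim},
\[
(Q_3-Q_4)+\gamma(1-Q_4)\le\sum_{\ell\ge1}(t'_\ell+\gamma)w_\ell\le\frac78\sum_{\ell\ge1}(1-t_\ell)w_\ell\le\gamma .
\]
Thus $Q_3\le(1+\gamma)Q_4$, that is, $1-r_3\le\gamma/(1+\gamma)$.
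Proposition \ref{prop:recursion} now gives \eqref{eq:stab1}.
\end{proof}

\subsection{The two-dimensional case}
\begin{proof}[Proof of \eqref{eq:stab2}]
For $d=2$, we have $\mathcal R=\Pi_2$, and hence $r_1=1-E$ by \eqref{eq:HZ}.
The first inequality follows from Proposition \ref{prop:recursion}.

For the second, we may assume \eqref{eq:normal}.
Write $f=\sum c_{m,n}H_{m,n}\phi$, so that $c_{0,0}=a$ and $c_{1,0}=c_{0,1}=c_{1,1}=0$.
We identify $H_{m,n}\phi$ with $z^mw^n/\sqrt{m!\,n!}$, and use the variables $(z_1,w_1,z_2,w_2)$ on the tensor square.
Then $\Pi_2$ preserves the bidegree in $(z,w)$, and its range in bidegree $(m,n)$ is spanned by
\begin{equation}\label{eq:range}
(z_2+z_1)^{m-j}(z_2-z_1)^j(w_2+w_1)^{n-j}(w_2-w_1)^j,\qquad0\le j\le\min(m,n).
\end{equation}

Fix $(m,n)$ with $N\coloneqq m+n\ge3$, and put $\ell=m-n$ and $D=N+\ell^2$.
For $F$ of bidegree $(m,n)$, let $F_{i,i'}$ be its coordinate along the normalized monomial $z_1^iw_1^{i'}z_2^{m-i}w_2^{n-i'}$.
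Define
\begin{multline*}
\Lambda(F)\coloneqq DF_{0,0}-2\ell(\sqrt m\,F_{1,0}-\sqrt n\,F_{0,1})\\
+\sqrt{2m(m-1)}\,F_{2,0}+\sqrt{2n(n-1)}\,F_{0,2}-2\sqrt{mn}\,F_{1,1}.
\end{multline*}
This functional vanishes on \eqref{eq:range}. Indeed, with $m'=m-2j$ and $n'=n-2j$, its value there is $\sqrt{m!\,n!}$ times
\[
D-2\ell(m'-n')+(m'^2-m)+(n'^2-n)-2m'n'=0 .
\]

We claim that $\abs{\Lambda(F)}^2\le2D^2\norm F^2$ if $F$ is symmetric, that is, if $F_{i,i'}=F_{m-i,n-i'}$.
The squares of the coefficients of $\Lambda$ other than $D$ add up to $D'\coloneqq4\ell^2N+2N(N-1)\le2D^2$.
If $N\ge5$, the indices occurring in $\Lambda$ are disjoint from their mirror images, so the squared norm of $\Lambda$ on symmetric functions is $(D^2+D')/2\le3D^2/2$.
If $N\in\{3,4\}$, the mirror image of $(0,0)$ still does not occur, and the squared norm is at most $D^2/2+D'$.
This is at most $2D^2$ in each of the five cases $(N,\abs\ell)=(3,1),(3,3),(4,0),(4,2),(4,4)$, which proves the claim.

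We apply the claim to the components of the symmetric function $(1-\Pi_2)(f\otimes f)$, whose squared norm is $E$.
Let $\gamma\coloneqq(\abs{c_{2,0}}^2+\abs{c_{0,2}}^2)^{1/2}$.
Since $2(z_1^2+z_2^2)=(z_1+z_2)^2+(z_1-z_2)^2$, the bidegrees $(2,0)$ and $(0,2)$ contribute $a^2\gamma^2$. Hence
\[
E\ge a^2\gamma^2+\frac12\sum_{m+n\ge3}\abs{ac_{m,n}+c'_{m,n}}^2,
\]
where
\[
c'_{m,n}=\frac{\sqrt{2m(m-1)}}{D}\,c_{2,0}c_{m-2,n}+\frac{\sqrt{2n(n-1)}}{D}\,c_{0,2}c_{m,n-2}.
\]
Both fractions are at most $1/\sqrt2$, because $2m,2n\le D$.
Therefore $\sum\abs{c'_{m,n}}^2\le\gamma^2\delta^2$.
The triangle inequality in $\ell^2$ gives
\[
2E\ge a^2\gamma^2+\delta^2\max(a-\gamma,0)^2\ge a^4\delta^2,
\]
where we minimized over $\gamma$ and used $a^2+\delta^2=1$.
\end{proof}

\section{A necessary condition for extremizers}\label{sec:EL}

Suppose that $f$ has the form \eqref{eq:normal} with $\delta>0$.
We set $X\coloneqq\delta^2/a^2$ and $\tau\coloneqq kX/3$, and define
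\begin{gather*}
W(\theta)\coloneqq\int\bigl((2k-1)(\Re h_\theta)^2+(\Im h_\theta)^2\bigr)d\nu,\qquad
L(\theta)\coloneqq\frac{4k}3\sqrt X\,\Re\int h_\theta\,d\nu,\\
Z\coloneqq\tau W+L .
\end{gather*}

\begin{proposition}\label{prop:EL}
If $f$ is an extremizer of \eqref{eq:Str} and $X\le1$, then
\begin{equation}\label{eq:necessary}
\avg\abs{1+Z}^\beta\ge\bigl((1+X)^\varepsilon(1-bX/3)\bigr)^\beta .
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:EL}]
Let $m(\theta)=\int\abs{f_\theta}^{2k}d\nu$ and $n(\theta)=\int\abs{f_\theta}^{2\varepsilon}\Re f_\theta\,d\nu$.
By \eqref{eq:Phi}, we have $\avg m^\beta=\Phi(f)$.
The function $t\mapsto\Phi(f+t\phi)/\norm{f+t\phi}_{L^2}^q$ is differentiable and maximal at $t=0$, which gives
\[
\avg m^{\beta-1}n=a\Phi(f).
\]
Integrating Proposition \ref{prop:pointwise} with $g=f_\theta/a=1+\sqrt Xh_\theta$, we get
\[
2ka\,n-b\,m\le3a^{2k}(1+Z).
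\]
We multiply by $m^{\beta-1}$, take the mean, and use H\"older's inequality to obtain
\[
(2ka^2-b)\Phi(f)\le3a^{2k}\Phi(f)^{1-1/\beta}\bigl(\avg\abs{1+Z}^\beta\bigr)^{1/\beta}.
\]
Since $\Phi(f)\ge\Phi(\phi)=1$ and $(2ka^2-b)/(3a^{2k})=(1+X)^\varepsilon(1-bX/3)>0$, the result follows.
\end{proof}

To bound the left-hand side of \eqref{eq:necessary} from above, we need the moments of $Z$.
If $d=1$, let $A_d\coloneqq3/8$ and let $y\in[0,1]$ be the $L^2$ norm of the even part of $h$.
If $d=2$, let $A_d\coloneqq1$ and $y\coloneqq1$. We write
\[
\overline W\coloneqq\avg W,\quad M\coloneqq(2k-1)k^{d/2},\quad
\lambda\coloneqq\frac43\Bigl(\frac{A_dX\varepsilon^4}{1+2\varepsilon}\Bigr)^{1/2},\quad
\sigma\coloneqq\frac83A_d\,\varepsilon v^3 .
\]

\begin{proposition}\label{prop:moments}
We have $0\le W\le M$, $-\lambda\le Z\le\tau M+\lambda$, and
\begin{equation}\label{eq:moments}
\avg Z=\tau\overline W,\qquad \avg Z^2\le\tau\bigl(\tau\avg W^2+2\overline W\lambda y+\sigma\bigr).
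\end{equation}
If $d=2$ and $7/4\le k\le2$, then $\overline W\le3/4$.
If $d=1$ and $3/2\le k\le7/4$, then
\begin{equation}\label{eq:W1}
\overline W\le0.612-0.086y^2,\qquad \avg W^2\le0.293\,(k+\varepsilon/\sqrt2)^2 .
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:moments}]
The bound $W\le M$ follows from $d\nu\le k^{d/2}\phi^2dx$.
By \eqref{eq:normal}, \eqref{eq:H1}, and \eqref{eq:H2}, we can write
\[
\int h_\theta\,d\nu=\sum_{j\ge2}\alpha_je^{-2ij\theta},\qquad \sum_{j\ge2}v^{-2j}\abs{\alpha_j}^2\le A_dy^2 .
\]
This function is bounded by $y(A_dv^4/(1-v^2))^{1/2}$, and its real part has mean zero and mean square at most $A_dv^4/2$.
Thus $\abs L\le\lambda y$, $\avg L=0$, and $\avg L^2\le\tau\sigma$.
Together with $W\ge0$, this proves the bounds on $Z$ and \eqref{eq:moments}.

Next, $W=kA+\varepsilon\Re B$, where $A=\int\abs{h_\theta}^2d\nu$ and $B=\int h_\theta^2\,d\nu$.
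We have $\abs B\le A$, and $B$ has only strictly negative frequencies in $\theta$.
Hence $\avg B=\avg B^2=0$, which gives
\begin{equation}\label{eq:WA}
\overline W=k\avg A,\qquad \avg W^2\le(k+\varepsilon/\sqrt2)^2\avg A^2 .
\end{equation}
Here $\avg A$ is the convex combination of the numbers $\mu_n$, respectively $\mu_{m,n}$, whose weights are the squared moduli of the Hermite coefficients of $h$.

Let $d=2$ and $s=\frac12+t$ with $0\le t\le\frac1{14}$.
The indices $(0,0)$, $(1,0)$, $(0,1)$, and $(1,1)$ do not occur in $h$.
By \eqref{eq:H2mono} and $\mu_{m,n}=\mu_{n,m}$, it suffices to note that
\[
\mu_{2,0}=s^2,\qquad\mu_{3,0}=s^3,\qquad\mu_{2,1}=s\bigl(\tfrac34-t+3t^2\bigr),\qquad\mu_{2,2}=\tfrac38+t^2+6t^4
\]
are all at most $3s/4$.

Let $d=1$ and $4/7\le s\le2/3$. Only indices $n\ge3$ occur in $h$. The functions
\[
k\mu_3=s^2+\tfrac32v^2,\qquad k\mu_4=\tfrac18(35s^3-60s^2+42s-12+3/s)
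\]
are convex in $s$ on this interval. Evaluating them at the endpoints gives $k\mu_3\le0.612$ and $k\mu_4\le0.526$.
Since $\overline W\le k\mu_3(1-y^2)+k\mu_4y^2$, the first bound in \eqref{eq:W1} follows.

For the second bound, note that $\avg A^2=\avg\int\abs{(h\otimes h)_\theta}^2\,d(\nu\otimes\nu)$.
This is a sum over the components of $h\otimes h$ in the eigenspaces of $\mathcal N$ on $\R^2$.
The components with eigenvalues $6$ and $7$ are multiples of $H_3\otimes H_3$ and $H_3\otimes H_4+H_4\otimes H_3$.
Their squared norms enter with the weights $\mu_3^2$ and $\mu_3\mu_4$, both less than $0.17$.
All other components have eigenvalue at least $8$.
By \eqref{eq:H2mono} and $sv\ge2/9$, their weights are at most
\[
\avg\bigl(1-\tfrac89\sin^2\theta\bigr)^4=\frac{1921}{6561}<0.293 .
\]
Thus $\avg A^2\le0.293$, and \eqref{eq:WA} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

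An extremizer exists by Shao's theorem, and $\Phi=1$ on normalized Gaussians.
It therefore suffices to show that every extremizer is a Gaussian.
Suppose that $f$ is a normalized extremizer with $\delta>0$, written in the form \eqref{eq:normal}.
Then $\Phi(f)\ge1$, so Proposition \ref{prop:Holder} applies.
We will contradict \eqref{eq:necessary}.

If $Z>-1$ and $c$ is a constant such that
\begin{equation}\label{eq:c}
2\int_0^1(1-t)(1+tZ(\theta))^{\beta-2}dt\le c\qquad\text{for all }\theta,
\end{equation}
then Taylor's formula and \eqref{eq:moments} give
\begin{equation}\label{eq:Taylor}
\Gamma\coloneqq\frac{\avg(1+Z)^\beta-1}{\beta\tau}\le\overline W+\frac c2(\beta-1)\bigl(\tau\avg W^2+2\overline W\lambda y+\sigma\bigr).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main} for $d=2$]
Here $3/4\le\varepsilon\le1$, $\beta=1/\varepsilon$, and $E<0.052$.
By \eqref{eq:stab2}, we have $\delta^2<0.572$ and $\delta^2(1-\delta^2)^2<0.104$.
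The function $t(1-t)^2$ is unimodal on $[0,1]$ and exceeds $0.104$ at both $t=1/7$ and $t=0.572$.
Hence $\delta^2<1/7$, that is, $X<1/6$.

The function $\psi(X)=(1+X)^\varepsilon(1-bX/3)$ satisfies $\psi(0)=1$, $\psi'(0)=k/3$, and
\[
\psi''(X)=-\frac{k\varepsilon}3(1+X)^{\varepsilon-2}(1+bX)\ge-\frac k3 .
\]
Thus $\psi(X)\ge1+\tau(1-X/2)$, and \eqref{eq:necessary} together with Bernoulli's inequality gives
\[
\Gamma\ge1-X/2>11/12 .
\]

On the other hand, $\lambda\le1/3$, so $(1+tZ)^{\beta-2}\le(1-t/3)^{-1}\le1+t/2$.
Hence \eqref{eq:c} holds with $c=7/6$. We also have
\begin{align*}
(\beta-1)\tau M&\le\frac{(1-\varepsilon)k^2(2k-1)}{18\varepsilon}\le0.142,\\
(\beta-1)\lambda&\le\frac{4\varepsilon(1-\varepsilon)}{3\sqrt{6(1+2\varepsilon)}}\le0.065,\\
(\beta-1)\sigma&=\frac83(1-\varepsilon)v^3\le0.053,
\end{align*}
because each middle expression is decreasing on $3/4\le\varepsilon\le1$.
Using $\overline W\le3/4$ and $\avg W^2\le M\overline W$ in \eqref{eq:Taylor}, we obtain
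\[
\Gamma\le\frac34+\frac7{12}\Bigl(\frac34\cdot0.142+\frac32\cdot0.065+0.053\Bigr)<0.9 .
\]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} for $d=1$]
For $7/2\le p\le4$, the assertion follows by applying the case $d=2$ to $f\otimes f$.
We may thus assume $1/2\le\varepsilon\le3/4$, and we have $\beta=2/\varepsilon\in[8/3,4]$.
Proposition \ref{prop:Holder} gives $E\le\frac29(1-\varepsilon)\le\frac19$, so \eqref{eq:stab1} yields
\begin{equation}\label{eq:X}
X\le\frac{56E}{24-35E}\le\frac{112}{181}(1-\varepsilon)\le\frac58(2-k)<\frac13 .
\end{equation}

By Bernoulli's inequality, the right-hand side of \eqref{eq:necessary} is at least
\[
(1+X)^2\Bigl(1-\frac{\beta bX}3\Bigr)=1+\beta\tau+X^2\Bigl(1-\frac{\beta b}3(2+X)\Bigr).
\]
Since $b\ge0$ and $2+X\le7/3$, it follows that
\begin{equation}\label{eq:lower1}
\Gamma\ge1+X\Bigl(\frac{11}{2k}-\frac{19}6\Bigr).
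\end{equation}

We turn to the upper bound. By \eqref{eq:X},
\begin{gather*}
\tau M\le\frac5{24}(2-k)(2k-1)k^{3/2}\le0.383,\\
\lambda^2\le\frac5{12}\cdot(1-\varepsilon)\varepsilon^3\cdot\frac{\varepsilon}{1+2\varepsilon}\le\frac5{12}\cdot\frac{27}{256}\cdot\frac3{10}<0.115^2,
\end{gather*}
where the function of $k$ in the first line is decreasing for $k\ge3/2$.
Hence $-1<Z\le1/2$, and \eqref{eq:c} holds with $c=2\int_0^1(1-t)(1+t/2)^2dt=11/8$.

Using $\beta-1=(2-\varepsilon)/\varepsilon$ and \eqref{eq:W1}, we estimate the three terms in \eqref{eq:Taylor} as follows:
\begin{align*}
\frac c2(\beta-1)\tau\avg W^2&\le\frac{11}{48}\cdot0.293\cdot(2-\varepsilon)(1+\varepsilon)\cdot\frac{(k+\varepsilon/\sqrt2)^2}{\varepsilon}\,X\\
&\le\frac{11}{48}\cdot0.293\cdot\frac94\cdot6.94\,X\le1.05X,\\
(\beta-1)^2\lambda^2&\le\frac5{12}\cdot\varepsilon(1-\varepsilon)(2-\varepsilon)\cdot\frac{\varepsilon(2-\varepsilon)}{1+2\varepsilon}\le\frac5{12}\cdot\frac38\cdot\frac25=\frac1{16},\\
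\frac c2(\beta-1)\sigma&=\frac{11}{16}(2-\varepsilon)v^3\le\frac{11}{16}\cdot\frac54\cdot\frac{27}{343}<0.07 .
\end{align*}
Here we used that, on $[1/2,3/4]$, the function $(k+\varepsilon/\sqrt2)^2/\varepsilon$ is convex, $\varepsilon(1-\varepsilon)(2-\varepsilon)$ is decreasing, and $(2-\varepsilon)v^3$ is increasing.

Combining \eqref{eq:Taylor} with \eqref{eq:lower1} and \eqref{eq:W1}, we arrive at
\[
1\le(0.612-0.086y^2)\Bigl(1+\frac{11}{32}y\Bigr)+X\Bigl(4.22-\frac{11}{2k}\Bigr)+0.07 .
\]
The first term is a concave cubic on $[0,1]$, whose maximum $0.710\ldots$ is attained near $y=0.85$.
By \eqref{eq:X}, the second term is at most
\[
\frac58\Bigl(13.94-4.22k-\frac{11}k\Bigr)\le\frac58\bigl(13.94-2\sqrt{46.42}\bigr)<0.2 .
\]
We conclude that $1\le0.72+0.2+0.07=0.99$, a contradiction.
\end{proof}

\end{document}
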